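\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\ad}{{\rm ad}}

\begin{document}

\title[Multiple mixing for connected groups]{Mixing actions of connected groups are mixing of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every mixing measure-preserving action of a connected locally compact second countable group is mixing of all orders. This answers Rokhlin's question on multiple mixing for these groups and proves a conjecture of Ryzhikov on actions of $\mathbb{R}^d$. For general abelian groups the answer is known to be negative. In that setting we prove that a failure of multiple mixing always produces a non-zero finite-dimensional space of functions of mean zero whose orbit under the centralizer of the action is countable.
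\end{abstract}

\maketitle

\section{Introduction}

The study of higher order mixing goes back to 1949, when Rokhlin \cite{Rokhlin} introduced it as an isomorphism invariant and verified it for ergodic automorphisms of compact abelian groups. Whether this invariant says more than ordinary mixing became one of the basic problems of ergodic theory.

Let $G$ be a locally compact second countable group and let $(X,\mu)$ be a standard probability space. An \textbf{action} of $G$ is a continuous homomorphism from $G$ to $\Aut(X,\mu)$, and we write $U_gf=f\circ g^{-1}$. The action is \textbf{$k$-fold mixing} if
$$
\int_X\prod_{j=1}^kU_{g_j(n)}f_j\,d\mu\longrightarrow\prod_{j=1}^k\int_Xf_j\,d\mu
$$
for all $f_1,\dots,f_k\in L^\infty(X)$ and all sequences with $g_i(n)^{-1}g_j(n)\to\infty$ for $i\neq j$. It is \textbf{mixing} if this holds for $k=2$, and \textbf{mixing of all orders} if it holds for every $k$. Rokhlin's setting was $G=\mathbb{Z}$, but his question makes sense for any $G$.

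\begin{ques}\label{Q}
(Rokhlin) Is every mixing action of $G$ mixing of all orders?
\end{ques}

Ledrappier \cite{Ledrappier} showed that the answer is negative for $\mathbb{Z}^2$. For transformations and flows, positive answers were found under additional assumptions on the action. Marcus \cite{Marcus} treated horocycle flows and Starkov \cite{Starkov} homogeneous flows. Kalikow \cite{Kalikow} treated rank one, Ryzhikov \cite{Ryz93,Ryz00} finite rank and flows of positive local rank, and Host \cite{Host} singular spectrum. Fayad and Kanigowski \cite{FK} treated a class of flows on surfaces. With an assumption on the group alone, Mozes \cite{Mozes} gave a positive answer for Lie groups whose adjoint representation is proper. His argument depends on non-commutativity and gives nothing for $\mathbb{R}^d$. Despite Ledrappier's example, Ryzhikov made the following conjecture more than thirty years ago (see \cite[Section 3]{Ryz24}).

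\begin{conjecture}\label{conj}
(Ryzhikov) Every mixing action of $\mathbb{R}^d$ is mixing of all orders.
\end{conjecture}

The evidence quoted in \cite{Ryz24} is a theorem of Tikhonov \cite{Tikhonov}, by which a mixing $\mathbb{Z}^d$-action with an extreme deviation from $3$-fold mixing does not extend to $\mathbb{R}^d$. We prove the conjecture, and we answer Question \ref{Q} for all connected groups.

\begin{theorem}\label{main}
Every mixing action of a connected locally compact second countable group is mixing of all orders.
\end{theorem}

We do not settle the case $G=\mathbb{Z}$. A recent preprint of OpenAI \cite{OpenAI} obtains pointwise convergence of multiple ergodic averages for every mixing transformation. We neither use that work nor have examined its proofs, and it or a companion paper may well contain an answer for $\mathbb{Z}$. A positive answer for $\mathbb{Z}$ implies the case $G=\mathbb{R}$ through the time-one map, so we claim no priority for that case. The same reduction is not available for $\mathbb{R}^d$ with $d\geq2$, since the statement for $\mathbb{Z}^d$ is false.

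Theorem \ref{main} follows from a result on arbitrary commuting transformations. We write $L^2_0$ for the space of square integrable functions of mean zero.

\begin{theorem}\label{centralizer}
Let $a_j(n)$, where $1\leq j\leq k$ and $n\in\mathbb{N}$, be pairwise commuting elements of $\Aut(X,\mu)$, and let $\mathcal{C}$ be their common centralizer in $\Aut(X,\mu)$. Suppose that $U_{a_i(n)}^{-1}U_{a_j(n)}\to0$ weakly on $L^2_0(X)$ whenever $i\neq j$. Then at least one of the following holds.
\begin{enumerate}
\item $\int\prod_jU_{a_j(n)}f_j\,d\mu\to\prod_j\int f_j\,d\mu$ for all $f_1,\dots,f_k\in L^\infty(X)$.
\item Some non-zero finite-dimensional subspace of $L^2_0(X)$ has a countable $\mathcal{C}$-orbit.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{commuting}
If a mixing action of a countable abelian group commutes with a weakly mixing flow, or with a rigid weakly mixing transformation, then it is mixing of all orders.
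\end{corollary}

Our starting point is an argument of Peng \cite[Section 5]{Peng}. To show that an $\alpha$-weakly mixing transformation with $0<\alpha<1$ cannot have non-trivial joinings with each of two disjoint ergodic systems, he computes the limit of a shifted product of conditional expectations in two ways. One way gives the factor $1-\alpha$. The other uses independence and gives $(1-\alpha)^2$. We make this comparison for the limit of a $k$-fold correlation. The scalar is replaced by $p=\Phi^*\Phi$, where $\Phi$ is the Markov operator of a joining, and the outcome is $p=p^{k-1}$ on the functions which take part in the correlation. The same two computations give a commutative algebra containing compact operators, and its minimal projections give the subspaces in Theorem \ref{centralizer}.

Several other ingredients have known sources. Sated extensions are due to Austin \cite{Austin}. Section \ref{freesec} is modelled on Parreau's factor which is disjoint from all mixing systems \cite{Parreau}; see also \cite{FMZ}. Relative products of pairwise independent joinings, and the families of Markov operators which they induce, appear in the work of King \cite{King} and Ryzhikov \cite{Ryz97}. The algebra in Section \ref{forms} is the classical centroid of a multilinear map. Case 1 in the proof of Theorem \ref{main} is the argument of Mozes \cite{Mozes}; see also \cite{Ryz91}.

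\section{Preliminaries}

\subsection{Systems and pairs}
All functions and Hilbert spaces are real. Until the end of Section \ref{orbit}, $\Gamma$ is a countable abelian group, and a \textbf{system} is a measure-preserving action of $\Gamma$ on a standard probability space, possibly with atoms. We identify a factor with an invariant $\sigma$-algebra. We write $A\vee V$ for the join of two $\sigma$-algebras, and $A\perp_YV$ when they are conditionally independent given $Y$. A random variable also stands for the $\sigma$-algebra it generates. We often use the chain rule: if $Y\subset V\subset V'$, $A\perp_YV$ and $A\perp_VV'$, then $A\perp_YV'$.

A \textbf{pair} $(W,Y)$ is a system $W$ with a factor $Y$. The disintegration of its measure over $Y$ is denoted by $(\mu_y)_{y\in Y}$. A pair $(Z,V)$ \textbf{extends} $(W,Y)$ if $W$ is a factor of $Z$, through a specified factor map, and
$$
Y\subset V,\qquad W\perp_YV.
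$$
This relation is transitive. If each term of a sequence $(W_n,Y_n)$ extends the previous one, then the inverse limit $(\bigvee W_n,\bigvee Y_n)$ extends every term, by the martingale theorem.

A coupling $\rho$ of two probability measures $\nu$ and $\nu'$ has a \textbf{Markov operator} $\Phi:L^2_0(\nu)\to L^2_0(\nu')$. It is the contraction given by $\langle\Phi f,g\rangle=\int f\otimes g\,d\rho$.

\subsection{Limits of correlations}
Fix sequences $a_1(n),\dots,a_k(n)$ in $\Gamma$ and a non-principal ultrafilter $\mathcal{U}$ on $\mathbb{N}$. For a system $Z$, let $Z^*$ be its ultrapower with the Loeb measure and the diagonal action of $\Gamma$. A uniformly bounded sequence $f_n\in L^\infty(Z)$ defines a function $[f_n]$ on $Z^*$ with integral $\lim_{\mathcal U}\int f_n$. For a factor $V$ of $Z$, we identify $V^*$ with the $\sigma$-algebra generated by the $[f_n]$ with $f_n\in L^\infty(V)$. Testing against these functions gives
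$$
\E([f_n]\mid V^*)=[\E(f_n\mid V)].
$$
In particular,
\begin{equation}\label{U1}
W^*\perp_{Y^*}V^*\quad\mbox{whenever $(Z,V)$ extends $(W,Y)$.}
\end{equation}

The map $f\mapsto[U_{a_j(n)}f]$ preserves products and integrals. It commutes with $\Gamma$ because $\Gamma$ is abelian. Hence there is an equivariant measure-preserving map $z_j:Z^*\to Z$ with
$$
f(z_j)=[U_{a_j(n)}f]\qquad\mbox{for }f\in L^\infty(Z).
$$
The images of $z_j$ in factors $V,W,\dots$ are denoted by $v_j,w_j,\dots$. For $f\in L^2(Z)$ we have
\begin{equation}\label{U2}
\E(f(z_j)\mid V^*)=\E(f\mid V)(v_j).
\end{equation}

The space $Z^*$ is in general not standard. However, each of its countably generated invariant $\sigma$-algebras defines a system. Also, a random variable with values in a standard Borel space has a regular conditional law given any $\sigma$-algebra $\mathcal{G}$. If $\xi\perp_{\mathcal{G}\vee\zeta}\eta$ for three such variables, then $\xi\perp_\zeta\eta$ under almost every conditional law of $(\xi,\eta,\zeta)$ given $\mathcal{G}$. Our identities between conditional laws and Markov operators can be tested on a countable algebra generating the Borel sets. So they are Borel conditions, and off a single null set they hold for all square integrable functions.

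\subsection{Sated objects}
We use Austin's energy increment argument \cite{Austin} twice, so we state it abstractly. Consider a class of objects, each having an underlying system, with a reflexive and transitive notion of extension which is accompanied by factor maps. Assume that every increasing sequence has a common extension whose system is generated by the systems in the sequence. Assume also that each object $O$ carries seminorms $\|\cdot\|_{O,1},\dots,\|\cdot\|_{O,r}$ on $L^2(O)$, which are bounded by $\|\cdot\|_2$ and do not decrease under extension. Call $O$ \textbf{sated} if $\|f\|_{O',i}=\|f\|_{O,i}$ for all $f\in L^2(O)$, all $i$ and all extensions $O'$ of $O$.

\begin{lemma}\label{sated}
Every object has a sated extension.
\end{lemma}
\begin{proof}
We build an increasing sequence $O_n$, starting from the given object, and fix a countable dense subset of each $L^2(O_n)$. We arrange that each $(f,i)$, with $f$ in one of these sets, is treated at infinitely many steps. When $(f,i)$ is treated at step $n$, choose $O_{n+1}$ so that $\|f\|_{O_{n+1},i}$ is within $2^{-n}$ of the supremum over all extensions of $O_n$. Let $O$ be the common extension. Any extension $O'$ of $O$ extends $O_n$, so $\|f\|_{O',i}\leq\|f\|_{O,i}+2^{-n}$ for infinitely many $n$. This gives equality on a dense subset of $L^2(O)$, and therefore everywhere.
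\end{proof}

\section{Correspondences are partial isometries}\label{forms}

In this section $k\geq3$, and $R$ is a bounded $k$-linear form on a product of separable Hilbert spaces $E_1\times\dots\times E_k$. For a tuple $\ff=(f_1,\dots,f_k)$, we write $R(\ff;j,g)$ for the value of $R$ after $f_j$ is replaced by $g$. Tuples of operators are applied and multiplied entrywise. Put
$$
N_j=\{g\in E_j\mid R(\ff;j,g)=0\mbox{ for all }\ff\},\qquad H_j=N_j^\perp.
$$

\begin{definition}
A tuple $B=(B_1,\dots,B_k)$ of bounded operators $B_j:H_j\to H_j$ is \textbf{central} if $R(\ff;j,B_jf_j)$ does not depend on $j$, for every $\ff\in\prod H_j$. A \textbf{block} of $R$ is a central tuple $e$ of orthogonal projections. It is \textbf{finite} if $e_1$ has finite rank, and \textbf{minimal} if it is non-zero and has no smaller non-zero block below it. We extend $e_j$ by zero on $N_j$.
\end{definition}

\begin{claim}\label{centroid}
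The central tuples form a commutative algebra, and each is determined by any one of its entries. If $B$ is central with self-adjoint entries and $t\in\mathbb{R}$, then $(1_{\{t\}}(B_j))_j$ is a block. There are only countably many minimal blocks, and every finite block is a finite sum of minimal ones.
\end{claim}
\begin{proof}
One entry determines the others because $H_j\cap N_j=0$. If $B$ and $C$ are central, then, displaying only three arguments,
\begin{align*}
R(B_1C_1f_1,f_2,f_3)&=R(C_1f_1,B_2f_2,f_3)=R(f_1,B_2f_2,C_3f_3)\\
&=R(B_1f_1,f_2,C_3f_3)=R(C_1B_1f_1,f_2,f_3).
\end{align*}
So $B_1$ and $C_1$ commute, and the same holds in every position. Moving first $B$ and then $C$ from position $i$ to position $j$ gives $R(\ff;i,B_iC_if_i)=R(\ff;j,C_jB_jf_j)$. Thus $BC$ is central.

It follows that polynomials in $B$ are central. For self-adjoint $B$, take polynomials converging boundedly and pointwise to $1_{\{t\}}$ on an interval containing the spectra of all $B_j$. This shows that the spectral projections form a block. Finally, the blocks form a Boolean algebra which embeds in the projections of the separable space $H_1$. This gives the last sentence.
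\end{proof}

Let $R'$ be a second such form, with spaces $E'_j$, $N'_j$ and $H'_j$.

\begin{definition}
A \textbf{correspondence} from $R$ to $R'$ is a tuple $\Phi$ of contractions $\Phi_j:E_j\to E'_j$ such that, for every $j$ and all choices of vectors,
\begin{align}
R'(\bg;j,\Phi_jf)&=R(\Phi^*\bg;j,f),\label{C1}\\
R(\ff;j,\Phi_j^*g)&=R'(\Phi\ff;j,g).\label{C2}
\end{align}
\end{definition}

The next lemma is our version of the comparison in \cite[Section 5]{Peng}.

\begin{lemma}\label{partial}
Let $\Phi$ be a correspondence from $R$ to $R'$. Then $\Phi_jH_j\subset H'_j$ and $\Phi_j^*H'_j\subset H_j$. On these spaces, $p=\Phi^*\Phi$ is a block of $R$ and $p'=\Phi\Phi^*$ is a block of $R'$. The map $e\mapsto\Phi e\Phi^*$ is a rank-preserving order isomorphism from the blocks below $p$ onto the blocks below $p'$.
\end{lemma}
\begin{proof}
By (\ref{C1}) and (\ref{C2}) we have $\Phi_jN_j\subset N'_j$ and $\Phi_j^*N'_j\subset N_j$. Taking orthogonal complements gives the first assertion.

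For $\ff\in\prod H_j$ we compute $R'(\Phi\ff)$ in two ways. By (\ref{C2}),
$$
R'(\Phi\ff)=R(\ff;j,p_jf_j)
$$
for every $j$, so $p$ is central. By (\ref{C1}) and the centrality of $p$,
$$
R'(\Phi\ff)=R(p\ff;j,f_j)=R(\ff;j,p_j^{k-1}f_j).
$$
Thus $p_j=p_j^{k-1}$. Since $p_j$ is positive and $k\geq3$, it is a projection. By symmetry $p'$ is a block, and $\Phi_j$ maps $p_jH_j$ isometrically onto $p'_jH'_j$.

If $B$ is central for $R$, then (\ref{C1}) gives
$$
R'(\bg;j,\Phi_jB_j\Phi_j^*g_j)=R(\Phi^*\bg;j,B_j\Phi_j^*g_j).
$$
Hence $\Phi B\Phi^*$ is central for $R'$. The same argument applies to $\Phi^*$, and the last assertion follows.
\end{proof}

\begin{lemma}\label{random}
Let $v_1,\dots,v_k$ be random variables with values in a standard Borel space, any $k-1$ of which are independent. Let $\Phi_j=\Phi_j(v_j)$ be contractions depending weakly measurably on $v_j$, such that $\Phi$ is almost surely a correspondence from $R$ to itself. Suppose that
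$$
A_C=\E\big(1_C(v_1)\Phi_1\big)
$$
is compact for every Borel set $C$. If $h\in H_1$ and $e_1h=0$ for every finite block $e$, then $\Phi_1h=0$ almost surely.
\end{lemma}
\begin{proof}
By Lemma \ref{partial} we may restrict all operators to the spaces $H_j$. Fix $C$ and $j\neq1$. Take two copies $v$ and $\tilde v$ of the random tuple which share the entries with index outside $\{1,j\}$ and are conditionally independent given those entries. Let $\Phi$ and $\tilde\Phi$ be the two correspondences. Since $v_1$ is independent of the shared entries, $v_1$ and $\tilde v_1$ are independent.

Apply (\ref{C2}) to $\tilde\Phi$ in position $1$, and to $\Phi$ in position $j$. We get
$$
R(\ff;1,\tilde\Phi_1^*\Phi_1f_1)=R(\tilde\Phi\ff;1,\Phi_1f_1)=R(\Phi\ff;j,\tilde\Phi_jf_j)=R(\ff;j,\Phi_j^*\tilde\Phi_jf_j).
$$
Multiplying by $1_C(v_1)1_C(\tilde v_1)$ and taking expectations gives
$$
R(\ff;1,A_C^*A_Cf_1)=R(\ff;j,B_jf_j),\qquad B_j=\E\big(1_C(v_1)1_C(\tilde v_1)\Phi_j^*\tilde\Phi_j\big).
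$$
Exchanging the two copies shows that $B_j$ is self-adjoint. So $(A_C^*A_C,B_2,\dots,B_k)$ is central with self-adjoint entries.

By Claim \ref{centroid}, every non-zero eigenvalue of the compact operator $A_C^*A_C$ gives a finite block. Thus $h$ is orthogonal to all the associated eigenspaces, which means that $A_Ch=0$. As $C$ was arbitrary, $\Phi_1h=0$ almost surely.
\end{proof}

\section{Every pair can be made free}\label{freesec}

From now on $k\geq3$. A joining of mixing systems need not be mixing. In this section we move all correlations of order less than $k$ into the base of a pair. For a pair $(Z,V)$ and $i\in J\subset\{1,\dots,k\}$, put
$$
\F_{i,J}(Z,V)=V^*\vee\bigvee_{j\in J\setminus\{i\}}z_j.
$$
When $J=\{1,\dots,k\}$ we write $\F_i(Z,V)$.

\begin{definition}
A pair $(W,Y)$ is \textbf{$J$-free} if
$$
\E\big(f(w_i)\mid\F_{i,J}(Z,V)\big)=0
$$
for every pair $(Z,V)$ extending $(W,Y)$, every $i\in J$ and every $f\in L^2(W)$ with $\E(f\mid Y)=0$. It is \textbf{free} if it is $J$-free for every proper subset $J$ of $\{1,\dots,k\}$.
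\end{definition}

This use of the word has nothing to do with stabilizers. Taking $(Z,V)=(W,Y)$, we see that in a free pair any $k-1$ of $w_1,\dots,w_k$ are conditionally independent given $Y^*$.

\begin{claim}\label{closure}
\begin{enumerate}
\item If $(W,Y)$ is free and $(Z,V)$ extends it, then $(W\vee V,V)$ is free.
\item If $(W,Y)$ is free, then so is $(W\times_YW,Y)$, where $W\times_YW$ is the relatively independent self-joining.
\item The inverse limit of an increasing sequence of free pairs is free.
\end{enumerate}
\end{claim}
\begin{proof}
(1) The functions on $W\vee V$ with zero conditional expectation on $V$ are spanned by the products $fF$, where $f\in L^\infty(W)$, $\E(f\mid Y)=0$ and $F\in L^\infty(V)$. An extension $(Z',V')$ of $(W\vee V,V)$ also extends $(W,Y)$, and $F(v_i)$ is $(V')^*$-measurable. This gives the required identity for $fF$.

(2) Call the two copies $W$ and $W'$. It is enough to consider products $ff'$ of bounded functions on $W$ and $W'$, one of which, say $f$, has zero conditional expectation on $Y$. If $(Z,V)$ extends $(W\vee W',Y)$, then $(Z,V\vee W')$ extends $(W,Y)$. Hence $f(w_i)$ has zero conditional expectation on $\F_{i,J}(Z,V\vee W')$. This $\sigma$-algebra contains both $w'_i$ and $\F_{i,J}(Z,V)$.

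(3) An extension of the limit $(W,Y)$ extends every $(W_n,Y_n)$. If $\E(f\mid Y)=0$, then $f_n=\E(f\mid W_n)$ satisfies $\E(f_n\mid Y_n)=0$, and $f_n\to f$ in $L^2$.
\end{proof}

\begin{lemma}\label{hull}
Let $Y\subset V\subset Z$ be systems. There are systems $Y'\subset V'\subset Z'$, containing $Y$, $V$ and $Z$ respectively, such that
\begin{enumerate}
\item $Z\perp_VV'$.
\item $A\perp_YY'$ for every factor $Y\subset A\subset Z$ such that $(A,Y)$ is free.
\item $(V',Y')$ is free.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that a triple $(Z',V',Y')$ containing $(Z,V,Y)$ extends it if (1) and (2) hold. This relation is transitive by the chain rule, because $(A\vee Y',Y')$ is free by Claim \ref{closure}(1). The inverse limit of an increasing sequence of triples extends every term. We apply Lemma \ref{sated} with the seminorm $\|\E(f\mid Y)\|_2$ on $L^2(Z)$. It remains to prove that if $(Z,V,Y)$ is sated, then $(V,Y)$ is free.

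Let $(V^+,Y^+)$ extend $(V,Y)$, let $J$ be a proper subset of $\{1,\dots,k\}$ and let $i\in J$. Put $Z^+=Z\times_VV^+$. From $Z\perp_VV^+$ and $V\perp_YY^+$ we get $Z\perp_YY^+$. Let $B\subset(Y^+)^*$ be any countably generated invariant $\sigma$-algebra containing $y_i$. Inside $(Z^+)^*$, consider the systems
$$
Y'=B\vee\bigvee_{j\in J\setminus\{i\}}v^+_j,\qquad V'=Y'\vee v_i,\qquad Z'=V'\vee z_i.
$$
We regard $Z$ as a factor of $Z'$ through $z_i$.

This triple extends $(Z,V,Y)$. Indeed, for $f\in L^2(Z)$, (\ref{U2}) gives
$$
\E\big(f(z_i)\mid(V^+)^*\big)=\E(f\mid V^+)(v^+_i)=\E(f\mid V)(v_i).
$$
Since $V'\subset(V^+)^*$, this proves (1). If $(A,Y)$ is free, then $(Z^+,Y^+)$ extends it, and $Y'\subset\F_{i,J}(Z^+,Y^+)$. So (2) follows from the definition of freeness.

Now let $f\in L^2(V)$ with $\E(f\mid Y)=0$. Since $(Z,V,Y)$ is sated, $\E(f(v_i)\mid Y')=0$. Every set in $(Y^+)^*$ belongs to some $B$ as above. Therefore $f(v_i)$ has zero conditional expectation on $\F_{i,J}(V^+,Y^+)$.
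\end{proof}

\begin{corollary}\label{freeing}
For every pair $(Z_0,V_0)$ there is a free pair $(Z,V)$ with $Z_0\subset Z$ and $V_0\subset V$ having the following property. Whenever $(Z_0,V_0)$ extends a free pair $(W,Y)$, so does $(Z,V)$, through the same factor map.
\end{corollary}
\begin{proof}
Apply Lemma \ref{hull} to $V_0\subset Z_0\subset Z_0$, and let $(Z,V)$ be the free pair it provides. The pair $(W\vee V_0,V_0)$ is free by Claim \ref{closure}(1). So $W\perp_{V_0}V$, and the chain rule gives $W\perp_YV$.
\end{proof}

\section{Joinings of a sated pair give correspondences}

We now apply Lemma \ref{sated} to the class of free pairs, with the $k$ seminorms $\|\E(f(w_i)\mid\F_i(W,Y))\|_2$. This is allowed by Claim \ref{closure}(3). Thus every free pair has a free extension $(W,Y)$ such that
\begin{equation}\label{sat}
\E\big(f(w_i)\mid\F_i(Z,V)\big)=\E\big(f(w_i)\mid\F_i(W,Y)\big)
\end{equation}
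for all $f\in L^2(W)$, all $i$ and all free extensions $(Z,V)$ of $(W,Y)$. We call such a free pair a \textbf{sated pair}, and we fix one for this section.

Let $\kappa$ be the conditional law of $(w_1,\dots,w_k)$ given $Y^*$. It is a random probability measure on $W^k$, and we denote its distribution by $\mathbb{P}$. Almost surely, any $k-1$ coordinates are independent under $\kappa$, and by (\ref{U2}) its marginals are $\kappa_j=\mu_{y_j}$. By the Cauchy--Schwarz inequality,
$$
R_\kappa(f_1,\dots,f_k)=\int f_1\otimes\dots\otimes f_k\,d\kappa
$$
is a bounded form on $\prod_jL^2_0(\kappa_j)$. We write $N_j(\kappa)$ and $H_j(\kappa)$ for its spaces from Section \ref{forms}. The integral above vanishes if $f_1$ has mean zero and some other $f_j$ is constant. Hence, for $f\in L^2(W)$ with $\E(f\mid Y)=0$,
\begin{equation}\label{null}
\E\big(f(w_1)\mid\F_1(W,Y)\big)=0\quad\mbox{if and only if}\quad f\in N_1(\kappa)\mbox{ almost surely}.
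\end{equation}

Suppose that $(Z,V)$ extends $(W,Y)$ through two factor maps $w,w':Z\to W$. They induce two factor maps $y,y':V\to Y$ and two copies $\kappa,\kappa'$ of the random measure on $Z^*$. For $v\in V$, let $\rho_v$ be the conditional law of $(w,w')$ given $v$. It is a coupling of $\mu_{y(v)}$ and $\mu_{y'(v)}$. Let $\Phi_v$ be its Markov operator.

\begin{theorem}\label{twoways}
If $(Z,V)$ is free, then $(\Phi_{v_1},\dots,\Phi_{v_k})$ is almost surely a correspondence from $R_\kappa$ to $R_{\kappa'}$.
\end{theorem}
\begin{proof}
Let $\Lambda$ be the conditional law of $(w_j,w'_j)_{j\leq k}$ given $V^*$. Almost surely, the following hold under $\Lambda$ for every $i$.
\begin{enumerate}
\item[(a)] The tuples $(w_j)_j$ and $(w'_j)_j$ have laws $\kappa$ and $\kappa'$.
\item[(b)] The pair $(w_j,w'_j)$ has law $\rho_{v_j}$, and any $k-1$ of these pairs are independent.
\item[(c)] $w_i$ is conditionally independent of $(w'_j)_{j\neq i}$ given $w'_i$.
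\item[(d)] $w_i$ is conditionally independent of $(w'_j)_{j\neq i}$ given $(w_j)_{j\neq i}$.
\end{enumerate}
Here (a) follows from (\ref{U1}), and (b) follows from (\ref{U2}) and the freeness of $(Z,V)$. For (c), apply (\ref{U2}) to the factor $V\vee w'$. It shows that $\E(f(w_i)\mid(V\vee w')^*)$ is a function of $(v_i,w'_i)$, while $(V\vee w')^*$ contains $V^*$ and all the $w'_j$. Finally, (d) follows from (\ref{sat}).

Let $f\in L^2_0(\kappa_i)$ and $g_j\in L^2_0(\kappa'_j)$. We compute
$$
I=\int f(w_i)\prod_{j\neq i}g_j(w'_j)\,d\Lambda
$$
in two ways. By (c), we may replace $f(w_i)$ by its conditional expectation given $w'_i$. Therefore $I=R_{\kappa'}(\bg;i,\Phi_{v_i}f)$. By (d), we may instead replace the product by its conditional expectation given $(w_j)_{j\neq i}$. By (b), this equals $\prod_{j\neq i}(\Phi_{v_j}^*g_j)(w_j)$. Therefore $I=R_\kappa(\Phi^*\bg;i,f)$. This proves (\ref{C1}), and exchanging $w$ with $w'$ proves (\ref{C2}).
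\end{proof}

Next we construct a joining to which Lemma \ref{random} applies.

\begin{lemma}\label{double}
There are systems $Y\subset Q\subset V\subset Z$ and factor maps $w,w':Z\to W$, both inducing the given map onto $Y$, such that
\begin{enumerate}
\item $(Z,V)$ is free and extends $(W,Y)$ through both $w$ and $w'$.
\item $(V,Q)$ is free.
\item The conditional law of $(w,w')$ given $Q$ is $\mu_y\times\mu_y$.
\item If $f\in L^2(W)$ and $\E(f\circ w\mid V\vee w')=0$, then $f\in N_1(\kappa)$ almost surely.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a countably generated invariant $\sigma$-algebra $B\subset Y^*$ for which $\kappa$ and $y_1$ are measurable. Then $B\vee w_1\vee\dots\vee w_k$ is a system. We rename its coordinates $\xi_1,\dots,\xi_k$, so that their conditional law given $B$ is $\kappa$. Let $Z_0$ be the relatively independent self-joining of this system over $B\vee\xi_k$, and denote the coordinates of the second copy by $\xi'_j$. Regard $Y$ as a factor of $B$ through $y_1$, and put
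$$
w=\xi_1,\qquad w'=\xi'_1,\qquad V_0=B\vee\bigvee_{1<j<k}(\xi_j\vee\xi'_j).
$$

Given $B$, each of $\xi'_1$ and $(\xi'_2,\dots,\xi'_{k-1})$ is independent of $\xi_k$, and hence of $(\xi_1,\dots,\xi_k)$. The first fact shows that $w\vee w'$ is a copy of $W\times_YW$. The second, together with the independence of $\xi_1,\dots,\xi_{k-1}$ given $B$, shows that $w$ has conditional law $\mu_y$ given $V_0$. By symmetry, $(Z_0,V_0)$ extends $(W,Y)$ through both maps.

We check (4) for $V_0$. Suppose that $\E(f\circ w\mid V_0\vee w')=0$, so in particular $\E(f\mid Y)=0$. Let $g$ be a bounded function of $(\xi_2,\dots,\xi_{k-1})$, and let $g'$ be its second copy. Then
$$
0=\E\big(f(\xi_1)\,g\,f(\xi'_1)\,g'\big)=\big\|\E\big(f(\xi_1)g\mid B\vee\xi_k\big)\big\|_2^2.
$$
Hence $f(\xi_1)$ is orthogonal to $L^2(B\vee\xi_2\vee\dots\vee\xi_k)$, and so $f\in N_1(\kappa)$ almost surely. Property (4) is preserved when $V_0$ is enlarged.

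By Corollary \ref{freeing}, enlarge $(Z_0,V_0)$ to a free pair $(Z_1,V_1)$ which extends $(W,Y)$ through both maps. Now apply Lemma \ref{hull} to $Y\subset V_1\subset Z_1$. It gives a free pair $(V,Q)$ with $Z_1\perp_{V_1}V$. Put $Z=Z_1\vee V$. Then (2) holds, and (1) follows from Claim \ref{closure}(1) and the chain rule. The pair $(w\vee w',Y)$ is free by Claim \ref{closure}(2). So $w\vee w'\perp_YQ$ by Lemma \ref{hull}(2), which gives (3).
\end{proof}

\begin{lemma}\label{finite}
Let $\varphi\in L^2(W)$ with $\E(\varphi\mid Y)=0$. Suppose that for $\mathbb{P}$-almost every $\kappa$, every finite block $e$ of $R_\kappa$ satisfies $e_1\varphi=0$. Then $\E(\varphi(w_1)\mid\F_1(W,Y))=0$.
\end{lemma}
\begin{proof}
Take the systems of Lemma \ref{double}. Since $w$ and $w'$ induce the same map onto $Y$, we have $\kappa=\kappa'$ on $Z^*$. Let $(\nu_q)_{q\in Q}$ and $(\nu_y)_{y\in Y}$ be the disintegrations of the measure of $V$. Let $h_\kappa$ be the orthogonal projection of $\varphi\in L^2_0(\kappa_1)$ onto $H_1(\kappa)$. It depends measurably on $\kappa$.

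We first condition on $Q^*$. This fixes $\kappa$, the variable $v_1$ has law $\nu_{q_1}$, and any $k-1$ of $v_1,\dots,v_k$ are independent because $(V,Q)$ is free. By Theorem \ref{twoways}, $(\Phi_{v_j})_j$ is almost surely a correspondence from $R_\kappa$ to itself. By Lemma \ref{double}(3), for every Borel set $C\subset V$,
$$
\int_C\rho_v\,d\nu_{q_1}(v)\leq\mu_{y_1}\times\mu_{y_1}.
$$
So $\int_C\Phi_v\,d\nu_{q_1}(v)$ is given by a bounded kernel, and it is compact. Lemma \ref{random} now shows that $\Phi_{v_1}h_\kappa=0$ almost surely.

Next we condition on $Y^*$ alone. This still fixes $\kappa$, and $v_1$ has law $\nu_{y_1}$ by (\ref{U2}). Hence $h_\kappa\in K_{y_1}$ almost surely, where
$$
K_y=\{f\in L^2_0(\mu_y)\mid\Phi_vf=0\mbox{ for $\nu_y$-almost every }v\}.
$$
The spaces $K_y$ are the kernels of the measurable field of operators $\int\Phi_v^*\Phi_v\,d\nu_y(v)$. So there are functions $f_m\in L^2(W)$ which belong to $K_y$ and span a dense subspace of it for almost every $y$. Each of them satisfies $\E(f_m\circ w\mid V\vee w')=0$. By Lemma \ref{double}(4), $K_{y_1}\subset N_1(\kappa)$ almost surely.

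Thus $h_\kappa\in H_1(\kappa)\cap N_1(\kappa)=0$. In other words, $\varphi\in N_1(\kappa)$ almost surely, and the lemma follows from (\ref{null}).
\end{proof}

\section{A failure of multiple mixing gives a countable orbit}\label{orbit}

\begin{proof}[Proof of Theorem \ref{centralizer}]
Let $\Gamma$ be the group generated by the $a_j(n)$, and suppose that (1) fails. After passing to a subsequence, some correlation converges to a number different from the product of the integrals. Then $x_1,\dots,x_k$ are not independent in $X^*$. Denote the trivial factor by $\mathbf{1}$. It follows that $(X,\mathbf{1})$ is not $\{1,\dots,k\}$-free.

\begin{claim}\label{two}
The pair $(X,\mathbf{1})$ is $J$-free whenever $|J|\leq2$.
\end{claim}
\begin{proof}
For $|J|=1$ this is (\ref{U2}). Let $J=\{i,j\}$, and let $X$ and $V$ be independent factors of $Z$. It is enough to show that
$$
\big\|\E\big(U_{a_i(n)}\varphi\cdot U_{a_j(n)}h\mid V\big)\big\|_2\longrightarrow0
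$$
for bounded $\varphi\in L^2_0(X)$ and $h\in L^2(Z)$. We may replace $h$ by $\E(h\mid X\vee V)$. By linearity and approximation we may then take $h=\psi F$ with $\psi\in L^\infty(X)$ and $F\in L^\infty(V)$. The norm is now $|\langle U_{a_i(n)}\varphi,U_{a_j(n)}\psi\rangle|\,\|F\|_2$, which tends to zero.
\end{proof}

Choose a minimal $J$ such that $(X,\mathbf{1})$ is not $J$-free. We keep $\Gamma$, discard the sequences with index outside $J$ and renumber the others. By Claim \ref{two} we still have $k\geq3$. Now $(X,\mathbf{1})$ is free, and there are $\varphi\in L^2_0(X)$ and an extension $(W,Y)$ of $(X,\mathbf{1})$ with
\begin{equation}\label{active}
\E\big(\varphi(w_1)\mid\F_1(W,Y)\big)\neq0.
\end{equation}
This is preserved when $W$ and $Y$ are enlarged. By Corollary \ref{freeing} and Lemma \ref{sated}, we may assume that $(W,Y)$ is a sated pair.

Since $X$ is independent of $Y$, almost every $\mu_y$ projects to $\mu$. So for almost every $\kappa$ the factor map $W\to X$ induces an isometry $\iota_\kappa:L^2_0(X)\to L^2_0(\kappa_1)$. Define
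$$
\mathcal{E}(\kappa)=\{\iota_\kappa^*(e_1H_1(\kappa))\mid e\mbox{ is a finite minimal block of }R_\kappa\mbox{ and }\iota_\kappa^*e_1\neq0\}.
$$
By Claim \ref{centroid}, this is a countable set of non-zero finite-dimensional subspaces of $L^2_0(X)$.

\begin{claim}\label{canonical}
Let $S\in\mathcal{C}$. Then $\mathcal{E}(\kappa')=U_S\mathcal{E}(\kappa)$ for $\mathbb{P}\times\mathbb{P}$-almost every $(\kappa,\kappa')$.
\end{claim}
\begin{proof}
Let $Z_0$ be the self-joining of $W$, with coordinates $w$ and $w'$, which is relatively independent over the graph joining $x'=Sx$ of $X$. Put $V_0=y\vee y'$. The variable $y'$ is independent of $x'$, and it is conditionally independent of $w$ given $x'$. So $y'$ is independent of $w$. Similarly, $y$ is independent of $w'$. Therefore $(Z_0,V_0)$ extends $(W,Y)$ through both maps. By Corollary \ref{freeing}, it is contained in a free pair $(Z,V)$ with the same property.

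The factors $y$ and $y'$ are independent, so by (\ref{U1}) the random measures $\kappa$ and $\kappa'$ are independent. By Theorem \ref{twoways}, $\Phi=(\Phi_{v_j})_j$ is almost surely a correspondence from $R_\kappa$ to $R_{\kappa'}$. Almost every $\rho_v$ is carried by the set $x'=Sx$, so the first entry of $\Phi$ satisfies
\begin{equation}\label{graph}
\Phi_1\iota_\kappa=\iota_{\kappa'}U_S,\qquad\Phi_1^*\iota_{\kappa'}=\iota_\kappa U_S^{-1}.
\end{equation}
These properties hold on a conull Borel set of values of $(\kappa,\kappa',v_1,\dots,v_k)$. Its projection to the first two entries is analytic and has full measure for $\mathbb{P}\times\mathbb{P}$. Fix $(\kappa,\kappa')$ in this projection, together with such a $\Phi$.

Let $p$ be the block of $R_\kappa$ given by Lemma \ref{partial}. By (\ref{graph}) we have $\Phi_1^*\Phi_1\iota_\kappa=\iota_\kappa$. Hence $e_1p_1\iota_\kappa=e_1\iota_\kappa$ for every block $e$. Suppose that $e$ is finite and minimal, and that $\iota_\kappa^*e_1\neq0$. Then $ep\neq0$, and so $e\leq p$. By Lemma \ref{partial}, $e'=\Phi e\Phi^*$ is a finite minimal block of $R_{\kappa'}$. The adjoint of the second identity in (\ref{graph}) gives
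$$
\iota_{\kappa'}^*\big(e'_1H_1(\kappa')\big)=\iota_{\kappa'}^*\Phi_1\big(e_1H_1(\kappa)\big)=U_S\,\iota_\kappa^*\big(e_1H_1(\kappa)\big).
$$
Thus $U_S\mathcal{E}(\kappa)\subset\mathcal{E}(\kappa')$. The reverse inclusion follows by symmetry.
\end{proof}

Apply Claim \ref{canonical} to the identity. By Fubini's theorem, there is a set $\mathcal{E}$ with $\mathcal{E}(\kappa)=\mathcal{E}$ for almost every $\kappa$. Applying the claim again gives $U_S\mathcal{E}=\mathcal{E}$ for every $S\in\mathcal{C}$.

Suppose that $\mathcal{E}$ is empty. Every finite block is a sum of finite minimal blocks, so for almost every $\kappa$ we have $e_1\varphi=0$ for all finite blocks $e$ of $R_\kappa$. By Lemma \ref{finite}, this contradicts (\ref{active}). So $\mathcal{E}$ is non-empty, and any of its elements satisfies (2).
\end{proof}

\begin{corollary}\label{connected}
In the setting of Theorem \ref{centralizer}, suppose that some connected subgroup of $\mathcal{C}$ leaves no non-zero finite-dimensional subspace of $L^2_0(X)$ invariant. Then (1) holds.
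\end{corollary}
\begin{proof}
The subspaces of a given finite dimension form a metric space, with the norm distance between projections, and $\mathcal{C}$ acts continuously on it. A countable connected subset of a metric space is a single point. So (2) is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{commuting}]
The case of a flow follows from Corollary \ref{connected}. Let $S\in\mathcal{C}$ be rigid and weakly mixing, and suppose that Theorem \ref{centralizer}(2) holds. The stabilizer of the subspace is a closed subgroup of countable index in the Polish group $\mathcal{C}$, so it is open by Baire's theorem. By rigidity it contains $S^m$ for some $m\geq1$. This is impossible, because $S^m$ is weakly mixing.
\end{proof}

\section{An answer to Question \ref{Q} for connected groups}

For a mixing action of $\mathbb{R}^d$, we can apply Corollary \ref{connected} with the image of $\mathbb{R}^d$ as the connected subgroup. This already proves Conjecture \ref{conj}. For general groups we need two more lemmas.

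\begin{lemma}\label{compact}
Let $K$ be a compact normal subgroup of $G$. If every mixing action of $G/K$ is mixing of all orders, then the same is true for $G$.
\end{lemma}
\begin{proof}
Take a mixing action of $G$ on $X$. The $K$-invariant subsets of $X\times X$ define a mixing action of $G/K$. By multilinearity, it is enough to consider correlations, of any length $k$, of bounded functions $f_j$ of mean zero. The functions $F_j=\int_KU_cf_j\otimes U_cf_j\,dc$ are bounded and $K$-invariant, and they have mean zero. So if $g_i(n)^{-1}g_j(n)\to\infty$ for $i\neq j$, then
$$
\int_{K^k}\Big(\int_X\prod_jU_{g_j(n)}U_{c_j}f_j\,d\mu\Big)^2dc_1\cdots dc_k=\int_{X\times X}\prod_jU_{g_j(n)}F_j\longrightarrow0.
$$
The inner integrals form an equicontinuous family of functions on $K^k$. Hence their values at the identity tend to zero.
\end{proof}

The next lemma rests on the classical structure of dense analytic subgroups, which goes back to Malcev. We include the argument.

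\begin{lemma}\label{Lie}
Let $G$ be a non-compact connected Lie group. There are an abelian subgroup $A$ and a connected subgroup $D$ of $G$ such that
\begin{enumerate}
\item $D$ centralizes $A$ and is not relatively compact.
\item Every sequence $g(n)$ for which $\Ad(g(n))^{\pm1}$ is bounded has a subsequence of the form $a(n)c(n)$, where $a(n)\in A$ and $c(n)$ converges.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L$ be the closure of $\Ad(G)$ in ${\rm GL}(\mathfrak g)$, and let $T$ be a maximal compact torus of $L$. Denote their Lie algebras by $\mathfrak l$ and $\mathfrak t$, and put $\mathfrak h=\ad(\mathfrak g)$. Since $\Ad(G)$ is dense in $L$, we have $[\mathfrak l,\mathfrak l]\subset\mathfrak h$. So the universal cover of $L$ maps onto the vector group $\mathfrak l/\mathfrak h$. Again by density, the image of $\pi_1(L)$ is dense there. The map $\pi_1(T)\to\pi_1(L)$ is onto, so the integer lattice of $\mathfrak t$ has dense image in $\mathfrak l/\mathfrak h$. It follows that $\mathfrak l=\mathfrak t+\mathfrak h$, and that $\exp(\mathfrak t\cap\mathfrak h)$ is dense in $T$.

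Therefore $(t,c)\mapsto t\,\Ad(c)$ is a submersion from $T\times G$ to $L$. Its image is an open subgroup, so it is onto. Every convergent sequence in $L$ thus lifts to a convergent sequence in $T\times G$. This proves (2) for the subgroup $A_0=\Ad^{-1}(T)$.

Put $\mathfrak d=\ad^{-1}(\mathfrak t)$. For $u,u'\in\mathfrak d$ the element $[u,u']$ is central, so $(\ad\,u)^2u'=0$. Since $\ad\,u$ is semisimple, $[u,u']=0$. Hence $D_0=\exp\mathfrak d$ is a connected abelian group, and $\Ad(D_0)$ is dense in $T$. For $a\in A_0$, choose $d_m\in D_0$ with $\Ad(d_m)\to\Ad(a)$. Since $\exp\mathfrak g$ generates $G$, we have $d_mgd_m^{-1}\to aga^{-1}$ for every $g\in G$. Taking $g\in D_0$ shows that $A_0$ and $D_0$ commute. Taking $g\in A_0$ then shows that $A_0$ is abelian.

If $D_0$ is not relatively compact, take $A=A_0$ and $D=D_0$. Otherwise $T=\Ad(\overline{D_0})$, so $A_0$ is the product of the center of $G$ and the compact group $\overline{D_0}$. In that case take $A$ to be the center and $D=G$.
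\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the Gleason--Yamabe theorem \cite{MZ}, a connected locally compact group has a compact normal subgroup whose quotient is a Lie group. By Lemma \ref{compact}, we may assume that $G$ is a connected Lie group. By the same lemma and induction on the dimension, we may assume that the center of $G$ contains no non-trivial torus. If $G$ is compact there is nothing to prove.

Take a mixing action of $G$, and suppose that $k\geq3$ is least such that the action is not $k$-fold mixing. Choose sequences $g_j(n)$ witnessing this. After passing to a subsequence, there is a probability measure $\lambda\neq\mu^k$ on $X^k$ with
$$
\int f_1\otimes\dots\otimes f_k\,d\lambda=\lim_n\int\prod_jU_{g_j(n)}f_j\,d\mu
$$
for all bounded $f_j$. Any $k-1$ coordinates are independent under $\lambda$. We are free to multiply all $g_j(n)$ on the left by a common element.

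\emph{Case 1: $\Ad(g_j(n)^{-1}g_i(n))$ is unbounded for some $i$ and $j$.} We may assume that $i=1$ and that $g_1(n)$ is the identity. Along a subsequence, choose $u(n)\to0$ in $\mathfrak g$ so that $\Ad(g_j(n)^{-1})u(n)$ converges to some $u_j$ for every $j$, and not all $u_j$ are zero. Note that $u_1=0$. Multiplying all $g_j(n)$ on the left by $\exp(tu(n))$ and passing to the limit, we see that $\lambda$ is invariant under the flow $\exp(tu_1)\times\dots\times\exp(tu_k)$.

Each $\ad\,u_j$ is a limit of conjugates of $\ad\,u(n)$, so it is nilpotent. If $\exp(\mathbb{R}u_j)$ is relatively compact, then $\ad\,u_j=0$, and the closure of $\exp(\mathbb{R}u_j)$ is a central torus. This forces $u_j=0$. Hence for $j$ in $J=\{j\mid u_j\neq0\}$ we have $\exp(tu_j)\to\infty$ as $|t|\to\infty$, and this flow is mixing.

The set $J$ is non-empty and proper, so the marginals of $\lambda$ on $X^J$ and $X^{J^c}$ are product measures. The flow is ergodic on $X^J$ and trivial on $X^{J^c}$. By the mean ergodic theorem these two groups of coordinates are independent. Thus $\lambda=\mu^k$, a contradiction.

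\emph{Case 2: all $\Ad(g_j(n)^{-1}g_i(n))$ are bounded.} Again let $g_1(n)$ be the identity, and take $A$ and $D$ from Lemma \ref{Lie}. Along a subsequence, $g_j(n)=a_j(n)c_j(n)$ with $a_j(n)\in A$ and $c_j(n)\to c_j$. Then $a_i(n)^{-1}a_j(n)\to\infty$ for $i\neq j$, so the transformations $a_j(n)$ satisfy the assumptions of Theorem \ref{centralizer}.

The image of $D$ is a connected subgroup of their centralizer. Since the action is mixing and $D$ is not relatively compact, $D$ leaves no non-zero finite-dimensional subspace of $L^2_0(X)$ invariant. By Corollary \ref{connected},
$$
\int f_1\otimes\dots\otimes f_k\,d\lambda=\lim_n\int\prod_jU_{a_j(n)}U_{c_j}f_j\,d\mu=\prod_j\int f_j\,d\mu.
$$
So $\lambda=\mu^k$ in this case too, a contradiction.
\end{proof}

\end{document}
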